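# Interpolation and Fourier Coefficients of Bounded Analytic Functions on the Tridisc

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an interpolation theorem with endpoint $H^\infty$ in three complex variables. Let $2<p<\infty$ and $1/p=(1-\theta)/2$. If the dyadic blocks of $f\in H^2(\mathbb T^3)$ have square summable $L_p$-norms, then $f$ belongs to $(H^2,H^\infty)_{\theta,p}$. It follows that every square summable family on $\mathbb N^3$ is dominated by the Taylor coefficients of a function in the tridisc algebra, and that such coefficients can be prescribed on any $\Lambda(p)$-set. This extends to three variables the theorems of de Leeuw–Kahane–Katznelson, Kislyakov and Paley.

&nbsp;

In [P], Pisier computed the interpolation spaces between spaces of regular operators defined on $H^1$ and on $H^\infty$. He observed that the argument applies to any couple of subspaces of $(L_1,L_\infty)$ obeying a vector valued form of Jones's theorem [J]. This leads one to ask what remains of Jones's theorem in several variables. For the real method on the polydisc, finite exponents are well understood (see [B2], [X], and [A] for the dependence on the dimension). The difficulty lies at $H^\infty$. Kislyakov and Xu [KX] proved that $(H^2,H^\infty)_{\theta,p}=H^p$ on the bidisc. They use a Calderón–Zygmund decomposition in one variable and an analytic cut-off in the other, which leaves no tool for a third variable.

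An older problem stops at the same place. By [LKK], every square summable sequence is dominated by the Fourier coefficients of a continuous function (see [N] for another approach). Kislyakov [K] proved in 1981 that the function can be taken in the disc algebra, and he obtained the same result for the bidisc algebra. To our knowledge the case of three variables has remained open, as has the three variable form of Paley's theorem [Pa] on prescribing lacunary coefficients. We settle both in Corollaries 5 and 6. They follow from Theorem 1, which extends the theorem of [KX] to the tridisc for a Besov subspace of $H^p$. We do not obtain this extension for the whole of $H^p$.

Let $\mathbb N=\{0,1,\dots\}$. We denote by $H^p$ the space of functions in $L_p(\mathbb T^3)$ with spectrum in $\mathbb N^3$, and by $A(\mathbb D^3)$ the space of continuous ones. For $s\in\{1,2,\dots\}^3$ and $f\in H^2$ we set
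$$Q_s=\{n\in\mathbb N^3: 2^{s_i-1}\le n_i+1<2^{s_i},\ i=1,2,3\},\qquad f_s=\sum_{n\in Q_s}\hat f(n)z^n .$$
For $2<p<\infty$, let $B_p$ be the space of all $f\in H^2$ such that
$$\|f\|_{B_p}=\Big(\sum_s\|f_s\|_p^2\Big)^{1/2}<\infty .$$
We refer to [BL] for the real interpolation method. The symbol $C_p$ denotes various constants depending only on $p$.

**Theorem 1.** *Let $2<p<\infty$. If $\|f\|_{B_p}\le1$ and $t>0$, there is a polynomial $F$ in $z_1,z_2,z_3$ such that*
$$\|F\|_\infty\le C_p\,t\qquad\text{and}\qquad\|f-F\|_2\le t^{1-p/2}.\tag{1}$$
*Moreover, if $1/p=(1-\theta)/2$, then*
$$B_p\subset(H^2,H^\infty)_{\theta,p}\subset H^p.\tag{2}$$

We will deduce this from a statement about martingales. The use of Brownian motion in such questions goes back to Varopoulos [V] and Maurey [Ma]. Müller [Mü] used it to prove Jones's theorem.

Let $(X_a)_{0\le a\le T}$ be a complex Brownian motion with $\mathbb E|X_a|^2=a$, defined on the Wiener space $W$. Let $(\mathcal F_a)$ be its filtration and $\mathbb E_a$ the associated conditional expectations. A function in $L_2(W)$ is called *analytic* if it is a constant plus a stochastic integral $\int\phi\,dX$. We denote by $I_a$ the space of analytic $h$ with $\mathbb E_ah=0$. The following facts are standard consequences of Itô's formula and of the martingale representation theorem (cf. [V]).

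(a) The operators $\mathbb E_a$ preserve analyticity and are multiplicative on bounded analytic functions. The space $I_a$ is stable under multiplication by bounded analytic functions and by bounded $\mathcal F_a$-measurable functions.

(b) For every real $\phi\in L_2$ there is a unique $R_a\phi\in I_a$ with real part $\phi-\mathbb E_a\phi$. We have $\|R_a\phi\|_2\le\sqrt2\|\phi\|_2$, and $R_a(1_G\phi)=1_GR_a\phi$ for $G\in\mathcal F_a$.

(c) Let $\psi$ be holomorphic near the half-plane $\{\operatorname{Re}z\ge-1/2\}$, with bounded derivative there and $\psi(0)=0$. If $h\in I_a$ and $\operatorname{Re}h\ge-1/2$, then $\psi(h)\in I_a$.

We work on $W^3$. A superscript $i$ indicates that a notion is applied in the $i$-th variable, the other two being parameters. We set $\mathcal H=I^1_0\cap I^2_0\cap I^3_0$.

A *grid* consists of three partitions $0=a^i_0<\dots<a^i_{M_i}=T$. Its *cells* are the triples $c=(c_1,c_2,c_3)$ with $1\le c_i\le M_i$, identified with the boxes $\prod_i\,]a^i_{c_i-1},a^i_{c_i}]$. A *slab* is obtained by fixing one index and a *line* by fixing two. Let
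$$\Pi_c=\prod_{i=1}^3\big(\mathbb E^i_{a^i_{c_i}}-\mathbb E^i_{a^i_{c_i-1}}\big).$$
This is an orthogonal projection on $L_2$. It preserves $\mathcal H$ and has norm at most $8$ on every $L_q$. We say that $g$ is *carried by* $c$ if $g\in\mathcal H$ and $\Pi_cg=g$. The maximal function of $g$ relative to the grid is
$$g^*=\max_{j,k,l}\big|\mathbb E^1_{a^1_j}\mathbb E^2_{a^2_k}\mathbb E^3_{a^3_l}\,g\big|.$$
Three applications of Doob's inequality give (cf. [C])
$$\|g^*\|_r\le\big(r/(r-1)\big)^3\|g\|_r\qquad(1<r<\infty).\tag{3}$$

We call $f$ *simple* if, for some grid,
$$f=\sum_c\varphi_c\prod_{i=1}^3\big(X^i_{a^i_{c_i}}-X^i_{a^i_{c_i-1}}\big),$$
where $\varphi_c\in L_p$ is $\mathcal F^i_{a^i_{c_i-1}}$-measurable for each $i$. Let $\nu_f$ be the measure on $[0,T]^3$ with density $\|\varphi_c\|_p^2$ on $c$, and let $[f]_p^2$ be its total mass. Refining the grid does not change $\nu_f$. If $\Sigma$ is a finite union of boxes, we refine the grid and keep only the cells inside $\Sigma$. This defines a simple function $f_\Sigma$ with $[f_\Sigma]_p^2=\nu_f(\Sigma)$.

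For $p\geq2$, martingale differences satisfy $\|\sum d_m\|_p\le C_p(\sum\|d_m\|_p^2)^{1/2}$. Applying this in each variable, we find
$$\|f\|_2\le[f]_p\qquad\text{and}\qquad\|f\|_p\le C_p[f]_p.\tag{4}$$
Let $f^t$ be obtained from $f$ by replacing $\varphi_c$ with $\varphi_c1_{\{|\varphi_c|\le t\|\varphi_c\|_p\}}$. Then
$$\|f-f^t\|_2\le t^{1-p/2}[f]_p\qquad\text{and}\qquad[f^t]_q\le t^{1-p/q}[f]_p\quad(q\ge p).\tag{5}$$

**Theorem 2.** *Let $2<p<\infty$. If $f$ is simple, $[f]_p\le1$ and $t>0$, there is $F\in\mathcal H$ satisfying* (1). *The constant does not depend on $T$.*

**Proof of Theorem 1, assuming Theorem 2.** It suffices to prove (1) up to constant factors, since these can be absorbed by rescaling $t$. By approximation we may assume that $f_s=0$ unless all $s_i<N$. Let $T=N+1$.

For $0\le j\le N$ let $\eta_j=X_{j+1}-X_j$. Let $\omega_j$ be the point where the martingale $\int_j^a(j+1-b)^{-1/2}dX_b$, $j\le a<j+1$, leaves the unit disc. It does leave, because its quadratic variation is unbounded. Then $\omega_j$ belongs to $I_j$ and is uniformly distributed on $\mathbb T$. The pairs $(\eta_j,\omega_j)$ are independent and identically distributed. By rotation invariance $\mathbb E(\eta_j\bar\omega_j^k)=0$ for $k\ne1$, while $\kappa=\mathbb E(\eta_j\bar\omega_j)>0$ by the Itô isometry.

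Put $r_j=1-2^{-j-1}$ for $j<N$, $r_N=1$, and $\rho_j=r_{j-1}/r_j$. Define
$$\xi_0=\omega_0,\qquad \xi_j=\xi_{j-1}\frac{\rho_j+\omega_j}{1+\rho_j\omega_j},\qquad Z=\xi_N .$$
Each $\xi_j$ is uniformly distributed on $\mathbb T$. By (a), $r_j\xi_j-r_{j-1}\xi_{j-1}\in I_j$. Hence $Z$ is analytic and $\mathbb E_{j+1}Z^m=r_j^m\xi_j^m$ for $m\ge0$. We claim that for $1\le j<N$ and $n\ge1$
$$\mathbb E(\eta_j\xi_{j-1}^n\mid Z)=\mu_j(n)Z^n,\qquad \mu_j(n)=\kappa(1+\rho_j)\,2^{-j-1}\,n\,(1-2^{-j})^{n-1}.\tag{6}$$
Indeed, the integral of $\eta_j\xi_{j-1}^n\bar Z^m$ vanishes for $m\le0$ by (a). For $m\ge1$ it equals
$$r_j^m\;\mathbb E(\xi_{j-1}^{n-m})\;\kappa\,m\rho_j^{m-1}(1-\rho_j^2),$$
which gives (6).

On the interval $2^{j-1}\le n<2^j$, the sequence $1/\mu_j(n)$ is a product of two monotone sequences which are bounded uniformly in $j$. Let $g_s$ be obtained from $z_1z_2z_3f_s$ by dividing its $n$-th coefficient by $\prod_i\mu_{s_i}(n_i)$. By M. Riesz's theorem and summation by parts, $\|g_s\|_p\le C_p\|f_s\|_p$. The function
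$$G=\sum_s g_s(\xi^1_{s_1-1},\xi^2_{s_2-1},\xi^3_{s_3-1})\,\eta^1_{s_1}\eta^2_{s_2}\eta^3_{s_3}$$
is simple, and $[G]_p\le C_p$. By (6), its conditional expectation given $(Z^1,Z^2,Z^3)=z$ is $z_1z_2z_3f(z)$.

This conditional expectation is a contraction on $L_2$ and on $L_\infty$, and by (a) it maps $\mathcal H$ into $z_1z_2z_3H^2$. Applying it to the function that Theorem 2 provides for $G$, and dividing by $z_1z_2z_3$, we obtain (1) with $F\in H^\infty$. A Fejér mean of high order gives a polynomial.

The second inclusion in (2) is clear. By (1) we have $B_p\subset(H^2,H^\infty)_{\theta,\infty}$. Choose $2<p_0<p<p_1<\infty$ and write $1/p=(1-\sigma)/p_0+\sigma/p_1$. The projections $f\mapsto f_s$ are uniformly bounded on $L_{p_0}$ and $L_{p_1}$, so that
$$K(t,f;B_{p_0},B_{p_1})\le C\Big(\sum_sK(t,f_s;L_{p_0},L_{p_1})^2\Big)^{1/2}.$$
Since $p\ge2$, Minkowski's inequality yields $B_p\subset(B_{p_0},B_{p_1})_{\sigma,p}$. The reiteration theorem now gives the first inclusion. ∎

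The proof of Theorem 2 is an induction on scales. We cut $f$ into small pieces, approximate each of them, and then modify the approximants so that few of them are large at any given point. The modification uses the following variant of Havin's lemma (cf. [B1]).

**Lemma 3.** *For every $0<\varepsilon<1$ there are $0<\delta<1$ and $C(\varepsilon)$ with the following property. Let $Y\subset W$ be an event, $a$ a time, and $G=\{\mathbb E_a1_Y\le\delta\}$. Then there is $u\in I_a$ such that*

(i) *$|u|+|1-u|\le1+\varepsilon$ and $\mathbb E|u|^2\le C(\varepsilon)\mathbb P(Y)$;*

(ii) *$|1-u|\le\varepsilon$ on $Y\cap G$;*

(iii) *$u$ vanishes outside $G$, and outside every set of $\mathcal F_a$ containing $Y$.*

**Proof.** Let $\alpha=\varepsilon/6$ and $\delta=\varepsilon^{1/\alpha}/2$. Put
$$h=(2\delta)^{-1}1_GR_a1_Y,\qquad v=(1+h)^{-\alpha},\qquad u=1-v.$$
Then $h\in I_a$ and $\operatorname{Re}h\ge-1/2$, so $u\in I_a$ by (c). Since $|v|\le2^\alpha\le1+\alpha$ and $|\arg v|\le\alpha\pi/2$, we have
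$$|v|+|1-v|\le|v|+\big|1-|v|\big|+|v|\alpha\pi/2\le1+6\alpha .$$
Also $|u|\le4\alpha|h|$, which completes the proof of (i). On $Y\cap G$ we have $\operatorname{Re}(1+h)\ge(2\delta)^{-1}$, whence (ii). Finally (iii) follows from (b). ∎

We will apply this construction in one variable of $W^3$. Note that if $Y$ is $\mathcal F^i_b$-measurable for one of the other two variables $i$, then so is $u$.

The next statement is the main point of the paper.

**Proposition 4.** *Let $M\ge2$, $\lambda>0$ and $q\ge5$ with $2^q\ge3M^2$. Consider a grid with $M_1,M_2,M_3\le M$, and for each cell $c$ a function $w_c\in L_q$ carried by $c$. Then there are a finer grid, a function $U$ with $0\le U\le1$, and linear maps $T_c$ from the space of functions carried by $c$ into $\mathcal H$, such that*
$$|T_cg|\le2g^*,\qquad|T_cg-g|\le4Ug^*,\tag{7}$$
$$\mathbb EU^2\le C(M)\sum_c\mathbb P(w_c^*>\lambda),\tag{8}$$
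$$\Big\|\sum_cT_cw_c\Big\|_q\le10^4\max_\ell\sum_{c\in\ell}\|w_c\|_q+4M^3\lambda.\tag{9}$$
*Here the maximal functions refer to the finer grid, and $\ell$ runs over the lines of the given one.*

**Proof.** The finer grid uses on each side the same partition $0=b_0<\dots<b_L=T$, which contains all the $a^i_j$. For $m\in\{0,\dots,L\}^3$ put $\mathbb E_m=\prod_i\mathbb E^i_{b_{m_i}}$. When all $m_i\ge1$, put $\Delta_m=\prod_i(\mathbb E^i_{b_{m_i}}-\mathbb E^i_{b_{m_i-1}})$.

Let $\operatorname{osc}(g)$ be the maximum of $|\mathbb E_mg-\mathbb E_{m'}g|$ over all $m,m'$ differing by one unit in one coordinate. Then $\|\operatorname{osc}(g)\|_q\to0$ as the mesh tends to $0$. This holds for products of three bounded functions of one variable, because Brownian martingales are continuous. It extends to all of $L_q$ by density and (3). We choose the partition so that $\|\operatorname{osc}(w_c)\|_q\le\lambda$ for every $c$.

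Put $Y_c=\{w_c^*>\lambda\}$ and $Y=\bigcup_cY_c$. For $i=1,2,3$ define
$$\tau^i_c=\min\Big\{l:\ \max_{m:\,m_i=l}|\mathbb E_mw_c|>\lambda\Big\},$$
with $\min\emptyset=\infty$. Thus $\tau_c^i\geq1$ is a stopping time in the $i$-th variable, and it is finite exactly on $Y_c$. The functions $w_c^*$ and $\tau^i_c$ are $\mathcal F^{i'}_{a^{i'}_{c_{i'}}}$-measurable for every $i'$. Let $\varepsilon=1/(18M^6)$, and let $\delta$ be given by Lemma 3.

To each cell $c$ we attach a list $\Gamma_c$ of triples $(i,\tau,u)$, where $i$ is a coordinate and $\tau,u$ are functions. We describe two kinds of triples. The list consists of these and of those obtained by permuting the three coordinates.

For the first kind, let
$$V_c=\Big\{\max_{j<c_1,\ k<c_2}\mathbb E^1_{a^1_j}\mathbb E^2_{a^2_k}1_Y>\delta\Big\},$$
so that $\mathbb P(V_c)\le M^2\mathbb P(Y)/\delta$. Apply Lemma 3 to $V_c$ in the third variable, with $a=0$. Add to the resulting function the indicator of $\{\mathbb E^3_01_{V_c}>\delta\}$, and call the sum $u$. The triple is $(3,0,u)$. Note that $|1-u|\le\varepsilon$ on the whole of $V_c$.

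For the second kind, let $\beta,\gamma$ be any cells with $\beta_1<c_1$ and $\gamma_1<c_1$. For $1\le l\le L$, apply Lemma 3 in the second variable, with $a=a^2_{\gamma_2}$, to the event
$$Y(l)=\{\tau^3_\beta\le l=\tau^3_\gamma\}.$$
Let $u_l$ be the resulting function. The set $\{\tau^3_\gamma=l\}$ is $\mathcal F^2_a$-measurable, so by (iii) the function $u_l$ vanishes outside it. Hence the $u_l$ have disjoint supports. The triple is $(3,\tau^3_\gamma,u)$ with $u=\sum_lu_l$.

Each list has at most $9M^6$ members. All of them satisfy $|u|+|1-u|\le1+\varepsilon$ and $\mathbb E|u|^2\le C(M)\mathbb P(Y)$. For the second kind this uses the disjointness of the supports of the $u_l$ and that of the events $Y(l)\subset Y$. Therefore (8) holds with
$$U=\min\Big(1,\sum_c\sum_{(i,\tau,u)\in\Gamma_c}|u|\Big).$$

For $g$ carried by $c$ we define
$$T_cg=\sum_m\Big[\prod_{(i,\tau,u)\in\Gamma_c}\big(1-u\,1_{\{m_i>\tau\}}\big)\Big]\Delta_mg .$$
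Let us check that $T_cg\in\mathcal H$. We have $\Delta_mg\in I^i_{b_{m_i-1}}$ for each $i$, and $\Delta_mg=0$ unless $b_{m_i-1}\ge a^i_{c_i-1}$ for each $i$. By (a), it suffices to see that for such $m$ every factor is, in each variable $i$, either analytic or $\mathcal F^i_{b_{m_i-1}}$-measurable.

A factor of the first kind is analytic in the third variable. In the variables $i=1,2$ it is $\mathcal F^i_{a^i_{c_i-1}}$-measurable, as is $V_c$. A factor of the second kind equals $1-\sum_{l<m_3}u_l$. It is analytic in the second variable. It is $\mathcal F^1_{a^1_{c_1-1}}$-measurable because $\beta_1,\gamma_1<c_1$. It is $\mathcal F^3_{b_{m_3-1}}$-measurable because $Y(l)$ is $\mathcal F^3_{b_l}$-measurable. Thus $T_cg\in\mathcal H$.

Now write each factor as $(1-u)+u1_{\{m_i\le\tau\}}$ and expand the product. We obtain, pointwise,
$$T_cg=\sum_{S\subset\Gamma_c}\pi_S\,\mathbb E_{m(S)}g,\qquad \pi_S=\prod_Su\prod_{\Gamma_c\setminus S}(1-u).\tag{10}$$
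Here $m_i(S)$ is the minimum of $L$ and of the times $\tau$ of those triples in $S$ whose coordinate is $i$. We have $\sum\pi_S=1$ and $\sum|\pi_S|\le(1+\varepsilon)^{9M^6}\le2$. For a given triple, the sets $S$ containing it contribute at most $2|u|$ to the last sum, and the other sets contribute at most $2|1-u|$. Since $\mathbb E_{m(\emptyset)}g=g$, this proves (7).

It remains to prove (9). Fix a point $x\in W^3$ outside a suitable null set. Say that $c$ is *stopped* if some triple of $\Gamma_c$ satisfies
$$|1-u(x)|\le\varepsilon\qquad\text{and}\qquad\tau(x)\le\tau^i_c(x).$$
Say that $c$ is *active* if $x\in Y_c$ and $c$ is not stopped. Whenever $m_i\le\tau^i_c(x)$, we have $|\mathbb E_mw_c|\le\lambda+\operatorname{osc}(w_c)$ at $x$. Hence (10) shows that every cell which is not active satisfies, at $x$,
$$|T_cw_c|\le2\varepsilon w_c^*+2\lambda+2\operatorname{osc}(w_c).\tag{11}$$

We claim that there cannot be ten active cells whose first indices are all distinct and whose second indices are all distinct. Suppose that there are.

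If two of them satisfy $\beta_1<c_1$ and $\beta_2<c_2$, then
$$\mathbb E^1_{a^1_{\beta_1}}\mathbb E^2_{a^2_{\beta_2}}1_Y\ge1_{Y_\beta}.$$
So $x\in V_c$ and $c$ is stopped, which is impossible. Thus the second indices of the ten cells decrease as the first ones increase.

By the Erdős–Szekeres theorem, the times $\tau^3(x)$ are weakly monotone along four of these cells. After exchanging the first two coordinates if necessary, we can name them $\beta,\alpha,\gamma,c$ in such a way that
$$\beta_1<\alpha_1<\gamma_1<c_1,\qquad\beta_2>\alpha_2>\gamma_2>c_2,\qquad\tau^3_\beta(x)\le\tau^3_\gamma(x)\le\tau^3_c(x).$$
Let $l=\tau^3_\gamma(x)$, so that $x\in Y(l)\subset Y_\beta$. Since $\alpha$ is not stopped, $x\notin V_\alpha$. As $\beta_1<\alpha_1$ and $\gamma_2<\alpha_2$, it follows that at $x$
$$\mathbb E^2_{a^2_{\gamma_2}}1_{Y(l)}\le\mathbb E^2_{a^2_{\gamma_2}}1_{Y_\beta}=\mathbb E^1_{a^1_{\beta_1}}\mathbb E^2_{a^2_{\gamma_2}}1_{Y_\beta}\le\delta .$$
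By Lemma 3 (ii), the triple of $\Gamma_c$ associated with $(\beta,\gamma)$ satisfies $|1-u(x)|\le\varepsilon$. Thus $c$ is stopped. This contradiction proves the claim.

The same claim holds for each pair of coordinates. For each pair, choose a maximal family of active cells whose indices are distinct in both coordinates. It has at most nine members. Let $D_i$ be the set of $i$-th indices occurring in the two families that involve $i$, so that $|D_i|\le18$.

By maximality, for every active $c$ and every pair $i\ne i'$ we have $c_i\in D_i$ or $c_{i'}\in D_{i'}$. Hence $c_i\in D_i$ for at least two values of $i$. The active cells are therefore covered by $3\cdot18^2=972$ lines. Together with (7) and (11), this gives almost everywhere
$$\Big|\sum_cT_cw_c\Big|\le1944\max_\ell\sum_{c\in\ell}w_c^*+\sum_c\big(2\varepsilon w_c^*+2\lambda+2\operatorname{osc}(w_c)\big).$$
There are at most $3M^2\le2^q$ lines, and $\|w_c^*\|_q\le2\|w_c\|_q$ by (3). Taking $L_q$-norms, we obtain (9). ∎

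**Proof of Theorem 2.** Assume first that $p\ge26$. Let $M=10^{56}$, and fix $q\ge p$ with $2^q\ge3M^2$. Call a number $K$ *admissible* if for every simple $f$ and every $t>0$ there is $F\in\mathcal H$ with
$$\|F\|_q\le Kt[f]_p\qquad\text{and}\qquad\|f-F\|_2\le t^{1-p/2}[f]_p .$$
For $t\le1$ one can take $F=0$. For $t\ge1$, the choice $F=f^t$ shows, by (4) and (5), that some finite $K$ is admissible. We will show that if $K$ is admissible, then so is $K/2+C_p$, where $C_p$ depends neither on $q$ nor on $K$.

Let $[f]_p=1$ and $t\ge1$. The measure $\nu=\nu_f$ has a density, so there is a grid with $M$ intervals on each side in which every slab has mass $1/M$. Call a line *heavy* if its mass exceeds $M^{-3/2}$. Partition the cube into four unions of cells $\Sigma_0,\dots,\Sigma_3$ as follows. The set $\Sigma_0$ consists of the cells lying on no heavy line. For $i\geq1$, each cell of $\Sigma_i$ lies on a heavy line parallel to the $i$-th axis.

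For $\Sigma_0$ we keep this grid. For $\Sigma_i$ with $i\ge1$, we replace the $i$-th partition by the trivial one. Fix one of the four sets $\Sigma$, and for each cell $c$ of its grid put $f_c=f_{\Sigma\cap c}$ and $\sigma_c=[f_c]_p$. Then
$$\sum_{c\in\ell}\sigma_c\le M^{-1/4}\ \text{ for every line }\ell,\qquad\sum_c\sigma_c\le M^{3/2}.\tag{12}$$
Both bounds follow from the Cauchy–Schwarz inequality. A line meeting $\Sigma_0$ has $M$ cells and mass at most $M^{-3/2}$. For $i\geq1$, a line of the coarser grid has mass at most $1/M$, and so it has at most $M^{1/2}$ cells with $\sigma_c\ne0$.

Apply the admissibility of $K$ to $f_c$, with $2M^{1/8}t$ in place of $t$, and then apply $\Pi_c$. We obtain $w_c$ carried by $c$ such that, with $e_c=w_c-f_c$,
$$\|w_c\|_q\le16M^{1/8}Kt\,\sigma_c,\qquad\|e_c\|_2\le2^{-12}M^{-3/2}t^{1-p/2}\sigma_c .\tag{13}$$
Here we have used $p/2-1\ge12$.

Now apply Proposition 4 with $\lambda=Rt$, where $R\ge1$ will be chosen below. Let $F_\Sigma=\sum_cT_cw_c$. By (9), (12) and (13),
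$$\|F_\Sigma\|_q\le\big(16\cdot10^4M^{-1/8}K+4M^3R\big)\,t\le\big(K/8+4M^3R\big)\,t .$$
On the other hand, (3), (4) and (13) give
$$\mathbb P(w_c^*>Rt)\le\mathbb P(f_c^*>Rt/2)+\mathbb P(e_c^*>Rt/2)\le C_pR^{-2}t^{-p}.$$
Let $1/r=1/2-1/p$. Since $0\le U\le1$ and $M$ is an absolute constant, (8) yields
$$\|U\|_r\le(\mathbb EU^2)^{1/r}\le C_pR^{-2/r}t^{1-p/2}.$$
Hence, by (7), Hölder's inequality and (3),
$$\|F_\Sigma-f_\Sigma\|_2\le\sum_c\big(2\|e_c^*\|_2+4\|U\|_r\|f_c^*\|_p\big)\le\big(2^{-8}+C_pR^{-2/r}\big)t^{1-p/2}.$$
We choose $R$, depending only on $p$, so that the last bracket is at most $1/4$. Adding the four functions $F_\Sigma$, we find that $K/2+16M^3R$ is admissible.

By iteration, $33M^3R$ is admissible for every large $q$. Let $q\to\infty$ and take a weak cluster point in $L_2$ of the corresponding functions $F$. It belongs to $\mathcal H$ and satisfies (1).

Finally let $2<p<26$. By (5) we have $[f^t]_{26}\le t^{1-p/26}$. Apply the case just proved to $t^{p/26-1}f^t$, with $t^{p/26}$ in place of $t$. This gives $F\in\mathcal H$ with $\|F\|_\infty\le Ct$ and $\|f^t-F\|_2\le t^{1-p/2}$. We conclude by (5), after rescaling $t$. ∎

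We turn to the applications to Fourier coefficients.

**Corollary 5.** *There is an absolute constant $C$ such that for every $a\in\ell_2(\mathbb N^3)$ there is $F\in A(\mathbb D^3)$ with*
$$\|F\|_\infty\le C\|a\|_2\qquad\text{and}\qquad|\hat F(n)|\ge|a_n|\quad\text{for all }n\in\mathbb N^3 .$$

**Proof.** By Khintchine's inequality, for any $b\in\ell_2(\mathbb N^3)$ there are signs such that $f=\sum\pm b_nz^n$ satisfies $\|f\|_{B_4}\le2\|b\|_2$. By Theorem 1, for each $t>0$ there is then a polynomial $P$ with
$$\|P\|_\infty\le C't\|b\|_2\qquad\text{and}\qquad\|f-P\|_2\le t^{-1}\|b\|_2 .$$

We now use the iteration of [LKK]. We may assume $a\ge0$. Let $F_0=0$. Given $F_m$, put
$$S_m=\{n:\ |\hat F_m(n)|<(1+2^{-m})a_n\},\qquad\alpha_m=\|a1_{S_m}\|_2 .$$
Choose $f$ and $P$ as above for $b=4a1_{S_m}$ and $t=2^{m+6}$, and set $F_{m+1}=F_m+P$.

For every $n$ we have $|\hat F_m(n)+\hat f(n)|\ge(1+2^{-m})a_n$. Therefore $|\hat f(n)-\hat P(n)|\ge2^{-m-1}a_n$ on $S_{m+1}$, and so $\alpha_{m+1}\le\alpha_m/8$. It follows that
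$$\|F_{m+1}-F_m\|_\infty\le2^8C'4^{-m}\|a\|_2 .$$
Thus $F_m$ converges uniformly to some $F\in A(\mathbb D^3)$ with $\|F\|_\infty\le C\|a\|_2$. Since $\alpha_m\to0$, each $n$ lies outside $S_m$ for all large $m$. Hence $|\hat F(n)|\ge a_n$. ∎

**Corollary 6.** *Let $\Lambda\subset\mathbb N^3$. Assume that, for some $p>2$ and some $C$, we have $\|g\|_p\le C\|g\|_2$ whenever $g$ has its spectrum in one of the sets $\Lambda\cap Q_s$. Then every $a\in\ell_2(\Lambda)$ is the restriction to $\Lambda$ of $\hat F$ for some $F\in A(\mathbb D^3)$.*

This applies to every $\Lambda(p)$-set in $\mathbb N^3$ with $p>2$, for instance to $\{(2^j,2^k,2^l):j,k,l\geq0\}$.

**Proof.** The function $\sum_{n\in\Lambda}a_nz^n$ has norm at most $C\|a\|_2$ in $B_p$. By Theorem 1 there is a polynomial $P$ with $\|P\|_\infty\le C'\|a\|_2$ and $\|a-\hat P|_\Lambda\|_2\le\|a\|_2/2$. Repeat with the remainder and sum the resulting series. ∎

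**Remarks.**

(i) By Corollary 5, the multipliers from $A(\mathbb D^3)$ into $\ell_1(\mathbb N^3)$ are exactly the elements of $\ell_2(\mathbb N^3)$. In particular, each of them extends to a bounded operator on $C(\mathbb T^3)$.

(ii) By (2) and Khintchine's inequality, if $f\in H^2$, then for almost all choices of signs the function $\sum\pm\hat f(n)z^n$ lies in $(H^2,H^\infty)_{\theta,p}$ for every $2<p<\infty$.

(iii) We do not know whether $(H^2,H^\infty)_{\theta,p}=H^p$ on the tridisc. The norm of $B_p$ enters through the additivity of $\nu_f$, which produces the gain $M^{-1/4}$ in (12). For a general $f\in H^p$, the pieces $f_c$ can be as large as $f$ on smaller sets, and this gain disappears.
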